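\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{cite}

\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{{\rm i}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Rational hypergeometric functions and double mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The singular limit $\omega_1/\omega_2\to1$ of hyperbolic integrals is applied to the double mirror
problem for Calabi--Yau linear sections of Pfaffian and symmetric determinantal varieties.
In all ranks, the genus zero instanton sums of two dual sections are shown to be expansions of the same
rational functions at $0$ and $\infty$. For every smooth section these sums are expressed through
Gromov--Witten invariants. In particular, the genus zero predictions of Hosono and Takagi for
the double quintic symmetroid are proved.
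\end{abstract}

\maketitle

Our starting point is the hyperbolic gamma function $\gamma(z)=\gamma^{(2)}(z;\omega_1,\omega_2)$ with
positive quasiperiods. It is meromorphic in $z$, with poles at $-j\omega_1-j'\omega_2$, $j,j'\in\Z_{\geq0}$,
and away from the poles it is continuous in all three variables. It equals $1$ at $z=(\omega_1+\omega_2)/2$ and satisfies
\begin{equation}\label{feq}
\gamma(z+\omega_{1,2})=2\sin\frac{\pi z}{\omega_{2,1}}\,\gamma(z),\qquad
\gamma(z)\gamma(\omega_1+\omega_2-z)=1 .
\end{equation}
The sign $\pm$ in the argument of a gamma function stands for the product over both signs.
For large $|{\rm Im}\,z|$ one has
\begin{equation}\label{decay}
|\gamma(g\pm z)|\leq{\rm const}\cdot
\exp\Big(-\frac{\pi(\omega_1+\omega_2-2\,{\rm Re}\,g)}{\omega_1\omega_2}\,|{\rm Im}\,z|\Big),
\end{equation}
uniformly for $g$, ${\rm Re}\,z$ and $\omega_{1,2}>0$ in compact sets \cite[Appendix A]{Rui}.

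Sarkissian and Spiridonov \cite{SS1} found that $\gamma$ degenerates to a Pochhammer symbol
$(x)_D=\Gamma(x+D)/\Gamma(x)$ when the quasiperiods merge. For $\omega_1=1+\delta/2$,
$\omega_2=1-\delta/2$ and $\delta\to0^+$, their formula takes the form
\begin{equation}\label{lim}
\gamma\big(\omega_1x-\omega_2(x+D)\big)=
\frac{(-1)^{D(D+1)/2}}{(2\pi\delta)^{D+1}}\Big(\frac1{(x)_{D+1}}+o(1)\Big),\qquad D\in\Z,
\end{equation}
locally uniformly in $x$ away from the poles. For $D=-1$ it holds by continuity, and the other cases follow
from (\ref{feq}). In \cite{SS2} they resolved the contour pinching caused by this limit and turned hyperbolic
integrals into finite sums of Mellin--Barnes integrals of rational functions. Multiple beta
integrals were treated in \cite{SS3}. Here we use their idea for a problem of enumerative geometry.

Fix $\ep\in\{0,1\}$ and integers $r,s\geq1$, and put
$$
m=r+s,\qquad n=2m+2\ep-1,\qquad V=\CC^n .
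$$
Let $B=\Lambda^2V$ for $\ep=1$ and $B=S^2V$ for $\ep=0$, so that $\dim B=nm$. Take a generic subspace
$L\subset B$ of codimension $nr$. For $\ep=1$ let $X\subset\PP(L)$ be the locus of tensors of rank at most $2r$.
For $\ep=0$ let $X$ be the double cover of this locus given by the two rulings of a quadric of rank $2r$.
Let $Y$ be built in the same way from $L^\perp\subset B^*$, with $s$ in place of $r$. Both $X$ and $Y$ are
Calabi--Yau varieties of dimension $2rs-1$. The double mirror conjecture says that their
genus zero curve counting theories are analytic continuations of each other.

For $(r,s)=(1,2)$ and $\ep=1$ this is R{\o}dland's conjecture on the Grassmannian and Pfaffian threefolds \cite{Ro},
confirmed in \cite{Tj,BCK}. For $(r,s)=(1,2)$ and $\ep=0$, $X$ is the double cover of the Reye congruence
and $Y$ is the double quintic symmetroid. Hosono and Takagi \cite{HT} discovered $Y$ at the second point of
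maximally unipotent monodromy of the Picard--Fuchs operator of $X$, and predicted its Gromov--Witten invariants.
The general conjecture comes from the dualities of two-dimensional symplectic and orthogonal
gauge theories \cite{HTo,Hori}, which were related on physical grounds to three-dimensional ones in \cite{ARW}.
For $\ep=1$ the stringy Hodge numbers and the categories of branes were compared in \cite{BL} and \cite{RS};
see \cite{EHKR} for recent work on brane transport. The twisted correlators of dual gauge theories were matched in
\cite{CMP} without equivariance for the rotation of the sphere. This gives the Yukawa coupling, but not the
Picard--Fuchs operator or the mirror map. As far as we know, in dimension greater than one the genus zero
conjecture has been established only for R{\o}dland's pair.

Theorem 3 below proves the conjecture for the rotation equivariant instanton sums, for all $r,s,\ep$.
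Theorem 4 expresses these sums through Gromov--Witten invariants whenever the variety is smooth.
Theorem 5 is the resulting proof of the Hosono--Takagi predictions.

\medskip

We first describe the rational functions involved. Let $\nu\in\{0,\frac12\}$, and let $a,b\in\CC^p$ be such that
$d_k=a_k-b_k\in\Z+\nu$ for all $k$. Call $\ell=\sum_kd_k$ the \emph{level}. For $N\in\Z+\nu$ and $u=v+N$ set
$$
w_N(v)=\prod_{k=1}^p\frac{\Gamma(b_k\pm v)}{\Gamma(a_k+1\pm u)}
=\prod_{k=1}^p\frac1{(b_k+v)_{d_k+1+N}\,(b_k-v)_{d_k+1-N}} .
$$
Poles coming from the first Pochhammer symbols will be called left, and those coming from the second ones right.
For polynomials $f,\varphi$ put
\begin{equation}\label{pair}
\langle f,\varphi\rangle=\sum_{N\in\Z+\nu}\int_{C_N}f(u)\varphi(v)w_N(v)\frac{dv}{2\pi\ii},
\end{equation}
where $C_N$ runs from $-\ii\infty$ to $\ii\infty$ and leaves each pole on its own side. We use (\ref{pair}) only when
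$\deg f+\deg\varphi\leq2(\ell+p)-2$. Then each integral equals the sum of the left residues, and also minus
the sum of the right ones. So the terms with $|N|>\max_kd_k$ vanish. For fixed $d_k$ the result is a rational
function of $b$, regular if no $b_j+b_k$ is an integer. Identities in $a,b$ are understood as identities
between such rational functions.

Put $t_r=r(r-1)/2+\ep r$, $\kappa_r=(-4)^{\ep r}2^{1-r-\ep}$ and
$\Delta(x)=\prod_jx_j^\ep\prod_{i<j}(x_j^2-x_i^2)$. Define
\begin{align}\label{F}
F_r(a,b)&=\kappa_r(-1)^{2\nu t_r}\det\big(\langle u^{2i+\ep},v^{2j+\ep}\rangle\big)_{0\leq i,j<r}\\
&=\frac{\kappa_r(-1)^{2\nu t_r}}{r!}\sum_{N_1,\dots,N_r}\int\Delta(u)\Delta(v)
\prod_{j=1}^rw_{N_j}(v_j)\frac{dv_j}{2\pi\ii}.\nonumber
\end{align}
The two expressions agree by Andr\'eief's formula. We shall also write
$$
\hat a_k=-\tfrac12-a_k,\qquad \hat b_k=\tfrac12-b_k,\qquad \hat d_k=-1-d_k,\qquad
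\Pi(a,b)=\prod\frac{\Gamma(b_j+b_k)}{\Gamma(a_j+a_k+1)},
$$
where the product is over $j<k$ for $\ep=1$ and over $j\leq k$ for $\ep=0$.

Let $\ep=1$ and $p=2m+4$, and consider the integral
$$
\mathcal H_r(g)=\frac1{2^rr!}\int_{C^r}
\frac{\prod_{j=1}^r\prod_{k=1}^p\gamma(g_k\pm z_j)}{\prod_j\gamma(\pm2z_j)\prod_{i<j}\gamma(\pm z_i\pm z_j)}
\prod_{j=1}^r\frac{dz_j}{\ii\sqrt{\omega_1\omega_2}} .
$$
Here $C$ is the imaginary axis, deformed to separate the poles of $\gamma(g_k+z)$ from those of $\gamma(g_k-z)$.
Rains proved \cite[Section 4]{Rains} that for $\sum_kg_k=(s+1)(\omega_1+\omega_2)$
\begin{equation}\label{rains}
\mathcal H_r(g)=\prod_{j<k}\gamma(g_j+g_k)\;\mathcal H_s(\hat g),\qquad
\hat g_k=\frac{\omega_1+\omega_2}2-g_k .
\end{equation}
We substitute $g_k=\omega_1b_k-\omega_2a_k$, so that $\hat g_k=\omega_1\hat b_k-\omega_2\hat a_k$.
The balancing condition holds for every $\delta$ if
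\begin{equation}\label{bal}
\sum_{k=1}^pb_k=-\sum_{k=1}^pa_k=s+1 .
\end{equation}
Then $\ell+p=2r+2$, and (\ref{F}) converges. We may assume that the numbers $\pm{\rm Im}\,b_k$ are all distinct.

By (\ref{feq}), $1/\gamma(\pm z)=-4\sin(\pi z/\omega_1)\sin(\pi z/\omega_2)$. The Vandermonde and Andr\'eief
formulas therefore give $\mathcal H_r=2^{-r}(-4)^{r^2}\det(K_{ij})_{0\leq i,j<r}$, where
$$
K_{ij}=\int_C\tau_i\Big(\frac z{\omega_1}\Big)\tau_j\Big(\frac z{\omega_2}\Big)
\prod_k\gamma(g_k\pm z)\frac{dz}{\ii\sqrt{\omega_1\omega_2}},\qquad
\tau_i(y)=\sin2\pi y\,\sin^{2i}\pi(y+\nu).
$$
As $\delta\to0^+$, the poles gather in clusters near the points $z=-N$, $N\in\Z+\nu$. Near such a point put
$$
z=\omega_1v-\omega_2u=-\omega_2N+\delta v .
$$
The pole $z=-g_k-j\omega_1-j'\omega_2$ belongs to the cluster $N=j+j'-d_k$ and sits at $v=-b_k-j$.
Thus the left poles of a cluster are exactly the left poles of $w_N$, and the same holds for the right poles.

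Move $C$ to the line ${\rm Re}\,z=\frac14$. We pick up the left residues with $N<0$ and minus the right residues
with $N\geq0$, finitely many in all. By (\ref{decay}) the integrand on the line is $O(e^{-4\pi|{\rm Im}\,z|})$
uniformly in $\delta$, so the line contributes $O(1)$. Each residue is an integral over a fixed small circle in
the $v$-plane, on which (\ref{lim}) applies with $D=d_k\pm N$. The signs in (\ref{lim}) multiply to
$(-1)^{\sum_k(d_k^2+d_k+N^2)}=(-1)^{2\nu m}$. Hence
$$
K_{ij}=(-1)^{2\nu m}\,\frac{4(\pi\delta)^{2i+2j+2}}{(2\pi\delta)^{4r+3}}
\big(\langle u^{2i+1},v^{2j+1}\rangle+o(1)\big)+O(1).
$$
The exponent of $\delta$ is at most $-5$, so the last term is negligible, and
$$
(2\pi\delta)^{r(2r+3)}\,\mathcal H_r(g)\to(-1)^{2\nu(mr+t_r)}F_r(a,b).
$$
The same applies to $\mathcal H_s(\hat g)$. The product in (\ref{rains}) is asymptotic to
$(-1)^\eta(2\pi\delta)^{s(2s+3)-r(2r+3)}\Pi(a,b)$, where
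$$
\eta=(m+1)\sum_kd_k^2+2(s+1)^2-(2m+3)(s+1)\equiv s+1+\nu(m+1)(m+2)\pmod 2 .
$$
Using $t_r+t_s=m(m+1)/2-rs$ to collect the signs, we arrive at the following identity.

\smallskip

{\bf Theorem 1.} For $\ep=1$, $p=2r+2s+4$ and parameters satisfying (\ref{bal}),
\begin{equation}\label{th1}
F_r(a,b)=(-1)^{s+1+2\nu(rs+1)}\,\Pi(a,b)\,F_s(\hat a,\hat b).
\end{equation}

\smallskip

The same argument for $s=0$ gives the type I rational beta integrals of \cite{SS2,SS3}.

For geometry we need an odd number of parameters and no balancing condition. Take $p=2m+1$ and arbitrary
$d_k\in\Z+\nu$. Adjoin three pairs $(a_k,b_k)$, $k>p$, with fixed $d_k$ and with
$b_k=\beta_k\Lambda+{\rm const}$, where $(\beta_k)=\pm(1,2,-3)$. Choose them so that the extended vectors
$\tilde a,\tilde b$ satisfy (\ref{bal}). The function $F_r(a,b)$ is given by the convergent expression (\ref{F})
for $\ell\geq-2s-1$, and in that range
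\begin{equation}\label{ext}
F_r(a,b)=\lim_{\Lambda\to+\infty}F_r(\tilde a,\tilde b)\prod_{k>p}b_k^{2r(d_k+1)} .
\end{equation}
To see this, multiply each entry of the determinant by $\prod_{k>p}b_k^{2d_k+2}$ and write it as a sum of left residues.
The range of $N$ does not depend on $\Lambda$. Near the old poles the normalized new factors tend to $1$ uniformly.
The new left poles lie inside the circles $|v+\beta_k\Lambda|=\Lambda/2$. On these circles the normalized new factors are
bounded and the rest of the integrand is $O(\Lambda^{-2})$, so they contribute $O(\Lambda^{-1})$.

In the same way, the analogue of (\ref{ext}) holds for $F_s(\hat a,\hat b)$ when $\ell\leq-2s$.
Put $e=\sum_{k>p}d_k=-2s-2-\ell$. Since the sum of any two $\beta_k$ is minus the third,
$$
\Pi(\tilde a,\tilde b)\sim\Pi(a,b)\prod_{k>p}b_k^{-\ell-p(d_k+1)}(-b_k)^{d_k-e-1},
$$
and therefore
\begin{equation}\label{pref}
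\Pi(\tilde a,\tilde b)\prod_{k>p}b_k^{2r(d_k+1)}\,\hat b_k^{-2s(\hat d_k+1)}\to-(-1)^{2\nu(s+1)}\Pi(a,b).
\end{equation}
At least one of the two inequalities for $\ell$ always holds. By (\ref{th1}) and (\ref{pref}), both limits
exist at every level and do not depend on the choice of the adjoined parameters. We take (\ref{ext}) as the
definition of $F_r$ at the levels where (\ref{F}) diverges.

The case $\ep=0$ is obtained by freezing two of the $2m+1$ pairs $(a_k,b_k)$ before taking the limit.
We set them equal to $(0,0),(-\frac12,\frac12)$ for $\nu=0$, and to $(0,\frac12),(-\frac12,0)$ for $\nu=\frac12$.
The passage to $(\hat a,\hat b)$ interchanges the two pairs, and their joint contribution to $w_N$ is
$-(-1)^{2\nu}/uv$. Identity (\ref{th1}) survives this specialization. Indeed, for $N\neq0$ the poles
of these two factors are all on one side. For $N=0$ the only new pinching comes from
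$v^2/(b_k^2-v^2)$ with $b_k\to0$, and its residues tend to zero. In terms of the remaining $n=2m-1$ pairs and their
level $\ell$, the functions $F_r$ and $\Pi$ for $\ep=1$ become $2^{2r-1}F_r$ and $2^{2\ell+n}\Pi$ for $\ep=0$.
The second statement is the duplication formula.

We need one more consequence of (\ref{th1}). Let $e_k$ be the standard basis vectors.
The shift $\hat b\to\hat b+e_k$ multiplies the integrand of $F_s$ by $\prod_{j=1}^s(\hat b_k^2-v_j^2)$.
A divided difference of order $s+1$ annihilates polynomials of degree $s$. So, for the extended vectors
and any set $\mathcal K$ of $s+2$ indices,
$$
\sum_{k\in\mathcal K}\frac{F_s(\hat a,\hat b+e_k)}{\prod_{l\in\mathcal K\setminus k}(\hat b_k^2-\hat b_l^2)}=0,
$$
where $\hat b$ is chosen so that all terms are balanced. Let $\mathcal K$ consist of $1,\dots,s+1$ and one
adjoined index, and let $\Lambda\to\infty$. At every level we obtain
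$$
F_s(\hat a,\hat b)=\sum_{k=1}^{s+1}\frac{F_s(\hat a,\hat b+e_k)}{\prod_{l\leq s+1,\,l\neq k}(\hat b_k^2-\hat b_l^2)} .
$$
The ratio $\Pi(a,b-e_k)/\Pi(a,b)$ depends only on $b$. We have thus proved the next statement.

\smallskip

{\bf Theorem 2.} For $\ep=0,1$ and $p=n$, one has at all levels
\begin{equation}\label{dual}
F_r(a,b)=(-1)^{s+2\nu s(r+1)}\,2^{(1-\ep)(2\ell+4s-1)}\,\Pi(a,b)\,F_s(\hat a,\hat b).
\end{equation}
Here $F_r$ is given by (\ref{F}) for $\ell\geq-2s-\ep$, and $F_s$ is given by (\ref{F}) for $\ell\leq1-2s-\ep$.
Moreover, there are rational functions $c_k(b)$, independent of $a$ and $\nu$, such that at all levels
\begin{equation}\label{low}
F_r(a,b)=\sum_{k=1}^{s+1}c_k(b)\,F_r(a,b-e_k).
\end{equation}

\smallskip

Formula (\ref{dual}) is the equivariant form of Hori's duality for symplectic and even orthogonal groups
with an odd number of flavours. Relation (\ref{low}) expresses level $\ell$ through level $\ell+1$.
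We now use it to carry a recurrence in $a$ from high levels to all levels.

Put $P(u)=\prod_{k=1}^n(a_k+u)$, and let $a-\frac12$ denote the shift of all components. The weight
$w_{N\mp1/2}$ for $a-\frac12$ equals $P(\pm u)$ times the weight $w_N$ for $a$. So, at high levels,
\begin{equation}\label{half}
\langle f,\varphi\rangle_{a-1/2}=\langle P(u)f(u-\tfrac12),\varphi\rangle_a
=\langle P(-u)f(u+\tfrac12),\varphi\rangle_a .
\end{equation}
In particular, the polynomials $\nabla f=P(u)f(u-\frac12)-P(-u)f(u+\frac12)$ pair to zero.
Since $n$ is odd, $\nabla u^j=2u^{n+j}+\dots$, and this polynomial has the parity of $j+1$. Hence every polynomial
of parity $\ep$ reduces modulo the image of $\nabla$ to a combination of $u^{2j+\ep}$, $0\leq j<m$.
Applying this to the half-sum of the two right-hand sides of (\ref{half}), we find
$$
\langle u^{2i+\ep},\varphi\rangle_{a-1/2}=\sum_{j=0}^{m-1}T_{ij}(a)\langle u^{2j+\ep},\varphi\rangle_a,
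\qquad 0\leq i<m,
$$
where $T_{ij}$ is a polynomial of degree at most $n+2i-2j$. If all $a_k=\sigma/2$ and $\sigma\to\infty$, then
$(\sigma^{2j-2i-n}T_{ij})$ tends to the matrix of multiplication by $(\frac12+y)^n$ on the parity $\ep$ part of
$$
\CC[y]\big/\big((\tfrac12+y)^n-(\tfrac12-y)^n\big).
$$
This matrix is invertible, because $y=-\frac12$ is not a root of the defining polynomial.

At high levels, let $\mathbf F(a,b)$ be the vector of maximal minors of the $m\times r$ matrix
$(\langle u^{2i+\ep},v^{2j+\ep}\rangle)$, multiplied by $\kappa_r(-1)^{2\nu t_r}$. Its first component is $F_r$, and
\begin{equation}\label{rec}
\mathbf F(a-\tfrac12,b)=(-1)^{t_r}\,\big(\textstyle\bigwedge^rT(a)\big)\,\mathbf F(a,b).
\end{equation}
Extend $\mathbf F$ to all levels by (\ref{rec}). We claim that its first component is still $F_r$.

Each component of $\mathbf F$ is obtained by inserting a Schur polynomial in $u_1^2,\dots,u_r^2$ into (\ref{F}).
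The shift $a\to a-e_k$ inserts $\prod_j(a_k^2-u_j^2)$. For $k=1,\dots,r+1$ these products span, over $\CC(a)$,
the elementary symmetric polynomials. So at high levels every component is the image of $F_r$ under a
difference operator in $a$ with coefficients in $\CC(a)$. Such operators commute with (\ref{low}). Thus $\mathbf F$
satisfies (\ref{low}) at high levels, and by (\ref{rec}) at all levels. The claim follows by downward induction on $\ell$.

Now we specialize to equal parameters. For $d\in\Z$ put
$$
Z^X_d(h)=\big((h)_{d+1}\big)^{nr}F_r(a,b),\qquad a_k=\frac{h+d}2,\quad b_k=\frac h2 .
$$
For generic $h$ this makes sense for large $d$, and then by (\ref{rec}) for all $d$. For a polynomial $f$ define
\begin{equation}\label{Phi}
\Phi_X(f;q)=\sum_{d\geq0}q^d\oint f(h+d)\,Z^X_d(h)\frac{dh}{2\pi\ii},
\end{equation}
where the integral is over a large circle. Define $Z_d^Y$ and $\Phi_Y$ by interchanging $r$ and $s$.
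Only convergent integrals enter (\ref{Phi}). It is the localization formula of \cite{BZ,CCP} for the rotation
equivariant instanton sum of the gauge theory with target $X$, written with Mellin--Barnes contours.

On this locus $\Pi=((h)_{d+1})^{-nm}$, and $(1-h)_{-d-1}=(-1)^{d+1}/(h)_{d+1}$. So (\ref{dual}) becomes
\begin{equation}\label{Zdual}
Z_d^X(h)=(-1)^{drs}\,2^{(1-\ep)(nd+4s-1)}\,Z^Y_{-2-d}(1-h).
\end{equation}
Also $Z^X_{-1}=0$. Indeed, for $d=-1$ one side of (\ref{dual}) is convergent, and all its terms vanish
because $d_k=\hat d_k=-\frac12$.

Divide the component of $((h)_{d+1})^{nr}\mathbf F$ with rows $i_1,\dots,i_r$ by
$(h+d)^{2(i_1+\dots+i_r)-r(r-1)}$, and call the resulting vector $\mathbf Z_d(h)$. Its first component is $Z_d^X$.
By (\ref{rec}) and the asymptotics of $T$,
$$
\mathbf Z_{d-1}(h)=M(h+d)\,\mathbf Z_d(h),\qquad d\in\Z,
$$
where the rational matrix $M(\sigma)$ is regular and invertible at $\sigma=\infty$. In particular, the expansions
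$\mathbf Z_d(h)=\sum_{k\geq k_0}\mathbf z_k(d)h^{-k}$ start from a common $k_0$. Their coefficients satisfy
$$
\mathbf z_k(d-1)-M(\infty)\mathbf z_k(d)=\sum_{j\geq1}M_j(d)\,\mathbf z_{k-j}(d)
$$
with matrices $M_j$ polynomial in $d$. By induction on $k$, each $\mathbf z_k(d)$ is an exponential polynomial
in $d$ on the whole of $\Z$. The same is then true of the integral $\rho_d$ in (\ref{Phi}).
For such a sequence $\sum_{d\geq0}\rho_dq^d$ is rational, and its expansion at infinity is $-\sum_{d<0}\rho_dq^d$.
Substituting (\ref{Zdual}) and changing $h$ to $1-h$, we obtain the double mirror relation.

\smallskip

{\bf Theorem 3.} For all $r,s\geq1$, $\ep=0,1$ and every polynomial $f$, the series $\Phi_X(f;q)$ and
$\Phi_Y(f;q)$ are rational functions of $q$. They are related by
\begin{equation}\label{main}
\Phi_X(f;q)=2^{(1-\ep)(4s-1)}\,\hat q^{\,2}\,\Phi_Y(\hat f;\hat q),\qquad
q\hat q=\frac{(-1)^{rs}}{2^{(1-\ep)n}},
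\end{equation}
where $\hat f(\sigma)=f(-1-\sigma)$.

\medskip

We turn to the enumerative meaning of $\Phi_X$. The cone of tensors of rank at most $2k$ in $B$ has dimension
$o_k=k(2n-2k+1-2\ep)$. So $\PP(L)$ misses the tensors of rank at most $2r-2$ exactly when
$o_{r-1}\leq nr$, that is, when
\begin{equation}\label{smooth}
r\leq2\qquad\text{or}\qquad(r,s,\ep)=(3,1,1).
\end{equation}
In the other cases $X$ is singular along these tensors. From now on we assume (\ref{smooth}).

Let $G=\CC^*\cdot Sp(2r)$ for $\ep=1$ and $G=\CC^*\cdot SO(2r)$ for $\ep=0$, and let $\chi$ be the similitude
character. A point $\psi\in V\otimes\CC^{2r}$ consists of columns $\psi_{\pm1},\dots,\psi_{\pm r}\in V$. Put
$\varrho(\psi)=\sum_i\psi_i\cdot\psi_{-i}\in B$, where the dot is the exterior or symmetric product.
By the first fundamental theorem of invariant theory, $\psi$ is $\chi$-semistable if and only if $\varrho(\psi)\neq0$.
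The group $G$ acts freely on the open set $U$ where ${\rm rk}\,\varrho(\psi)\geq2r-1$, and
$$
X=\{\psi\in U:\varrho(\psi)\in L\}/G .
$$
This variety is smooth by Bertini's theorem. Let $H$ be the hyperplane class, which corresponds to $\chi$.
The bundle associated with $\CC^{2r}$ has Chern roots $H/2\pm x_i$.

For a power series $g$ in $H$ and the $x_i^2$, symmetric in the latter, we have
\begin{equation}\label{int}
\int_Xg=\frac{\kappa_r}{r!}\Res_{H=0}\,\Res_{x_1=\dots=x_r=-H/2}\;
\frac{H^{nr}\Delta(x)^2\,g}{\prod_i(H^2/4-x_i^2)^n}.
\end{equation}
To prove this, divide by the parabolic subgroup preserving $\mathcal U={\rm span}(\psi_1,\dots,\psi_r)$
instead of $G$. The quotient $\mathcal P$ is a bundle over $X$ whose fibre is a maximal isotropic Grassmannian,
with Euler characteristic $2^{r-1+\ep}$. The relative Euler class is $\prod(x_i+x_j)$, over $i\leq j$ for $\ep=1$
and over $i<j$ for $\ep=0$. On the other hand, the map $\psi\mapsto(\mathcal U,\varrho(\psi))$ identifies
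$\mathcal P$ with the intersection of $nr$ divisors of class $H$ in the projective bundle
$\PP(\mathcal U\cdot V)$ over ${\rm Gr}(r,V)$. The Chern roots of $\mathcal U^*$ are $y_i=H/2+x_i$. The bundle
$\mathcal U\cdot V$ is the quotient of $\mathcal U\otimes V$ by $S^2\mathcal U$ for $\ep=1$ and by
$\Lambda^2\mathcal U$ for $\ep=0$. The usual formulas for projective bundles and Grassmannians give
$$
\int_{\mathcal P}g'=\frac1{r!}\Res_{H=0}\Res_{y=0}
\frac{g'\,H^{nr}\prod_{i\neq j}(y_i-y_j)\prod(H-y_i-y_j)}{\prod_iy_i^n(H-y_i)^n}
$$
for $g'$ symmetric in the $y_i$. Taking $g'=2^{1-r-\ep}g\prod(x_i+x_j)$ yields (\ref{int}).

For $d\geq0$ introduce the finite sums over $N\in\Z+d/2$
$$
E_i^d(x;\hbar)=\sum_{|N|\leq d/2}\frac{(x+N\hbar)^{2i+\ep}}
{\prod_{j=1}^{d/2+N}(\frac H2+x+j\hbar)^n\,\prod_{j=1}^{d/2-N}(\frac H2-x+j\hbar)^n}
$$
and set
\begin{align}\label{I0}
I_d^\circ(\hbar)&=(-1)^{dt_r}\,\frac{\det\big(E^d_{i-1}(x_k;\hbar)\big)_{1\leq i,k\leq r}}{\Delta(x)},\\
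I_X(q,\hbar)&=\sum_{d\geq0}q^{d+H/\hbar}\,I_d^\circ(\hbar)\prod_{j=1}^d(H+j\hbar)^{nr}.\label{I}
\end{align}
Since $E_i^d$ has parity $\ep$ in $x$, the ratio (\ref{I0}) is a power series in $H$ and the $x_k^2$, symmetric
in the latter. So it defines a cohomology class on $X$. Each term of (\ref{I}) is homogeneous of degree zero
in $H,x,\hbar$. Hence
\begin{equation}\label{hom}
q^{-H/\hbar}I_X=\varpi_0(q)+\varpi_1(q)H/\hbar+O(\hbar^{-2}).
\end{equation}

Let us compute (\ref{Phi}) by residues. A left and a right pole of $w_N$ can meet only at $h=-d_1$ with
$0\leq d_1\leq d$. Put $h=H-d_1$ and $d_0=d-d_1$, treating $H$ as a small complex variable.
The pinching points are labelled by $N_0\in\Z+d_0/2$ and $N_1\in\Z+d_1/2$ with $|N_0|\leq d_0/2$ and
$|N_1|\leq d_1/2$. Near such a point $u=x+N_0$, $v=x-N_1$, and the two poles are $x=\mp H/2$. The remaining
left residues are holomorphic at $H=0$. Splitting each Pochhammer symbol at its small factor, we get
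$$
\langle u^{2i+\ep},v^{2j+\ep}\rangle=\Res_{x=-H/2}\frac{E_i^{d_0}(x;1)E_j^{d_1}(x;-1)}{(H^2/4-x^2)^n}
+(\text{holomorphic at }H=0).
$$
Consider the matrix formed by the first terms. By Andr\'eief's formula, any of its $k\times k$ minors is a $k$-fold
residue with numerator divisible by $\Delta(x_1,\dots,x_k)^2$. Rescaling $x$ by $H$ shows that this minor has a
pole of order at most $o_k$ at $H=0$. The factor $((h)_{d+1})^{nr}$ has a zero of order $nr$, and $o_k\leq nr$
for $k<r$. So only the full determinant of the first terms contributes to the residue in $H$.
Comparing with (\ref{int}) and summing over $d_0,d_1$, we find
\begin{equation}\label{fact}
\Phi_X(f;q)=\int_X\big(f(\theta)I_X(q,1)\big)\,I_X(q,-1),\qquad\theta=q\frac d{dq}.
\end{equation}
Factorizations of this type go back to Givental \cite{Giv}; for Grassmannians see \cite{UY}.

It remains to compare $I_X$ with the generating function of Gromov--Witten invariants
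$$
J_X(Q,\hbar)=Q^{H/\hbar}\Big(1+\sum_{\beta\neq0}Q^{H\cdot\beta}\,
{\rm ev}_*\frac{[\overline M_{0,1}(X,\beta)]^{\rm vir}}{\hbar(\hbar-\Psi)}\Big),
$$
where $\Psi$ is the cotangent class. In view of (\ref{hom}) and the dilaton and divisor equations, it suffices
to show that $I_X$ lies on Givental's cone of $X$.

First, $I_d^\circ$ is the degree $d$ term of the quasimap $I$-function of $U/G\subset[V\otimes\CC^{2r}/G]$.
The computation follows \cite{BCK,Webb}. We recall it because the stability hypothesis imposed in \cite{Webb} on the
maximal torus fails for $r\geq2$. A rotation invariant quasimap $\PP^1\to U/G$ whose only base point is $0$ has the form
$t\mapsto\lambda(t)\psi$. Here $\psi\in U$, and $\lambda$ is a cocharacter with weights $d/2\pm N_i$ on $\CC^{2r}$.
No column of a point of $U$ vanishes, so $|N_i|\leq d/2$. For each conjugacy class of $\lambda$ these quasimaps
form the flag bundle over $U/G$ associated with the parabolic subgroup of $\lambda$. In the inverse Euler class of the
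virtual normal bundle, the weights of $V\otimes\CC^{2r}$ give the denominators in $E_i^d$. A pair of roots
$\pm\alpha$ with $\alpha(N)>0$ gives $(-1)^{\alpha(N)-1}\alpha(x+N\hbar)$. The push-forward to $U/G$ divides
by the product of the corresponding $-\alpha(x)$ and sums over the Weyl orbit of $N$. Since
$\sum_{\alpha>0}\alpha(N)\equiv dt_r\pmod2$, the result is (\ref{I0}).

The scheme $\varrho^{-1}(L)$ is in general not a complete intersection, so quasimap wall-crossing
cannot be quoted for it directly. We use the following three results.

(a) Let $\mathcal A$ be a smooth projective GIT quotient of a vector space, with free action on the semistable locus.
Suppose that a torus commuting with the group acts on $\mathcal A$ with isolated fixed points and isolated
one-dimensional orbits. Then the quasimap $I$-function of $\mathcal A$ twisted by a convex bundle lies on the twisted
cone \cite[Sections 6 and 7]{CFK}. Its restriction to the smooth zero locus of a generic section lies on the cone of
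that locus \cite{Co}.

(b) Let $W$ be an affine variety with local complete intersection singularities, acted on by a reductive group.
(It may be reducible, as happens for quiver varieties.) If its stable locus is smooth, nonempty and equal to the
semistable one, then the quasimap $I$-function lies on the cone of the quotient \cite{Zhou}.

(c) Let $X\subset X'$ be a smooth divisor of a base point free class $H$ in a smooth projective variety.
Multiply the degree $d$ term of $J_{X'}$ by $\prod_{j=1}^d(H+j\hbar)$ and restrict to $X$. The result lies on the
cone of $X$ \cite{CG,Co}.

Let $\ep=1$. We make the symplectic form a variable $\Omega\in\Lambda^2(\CC^{2r})^*\otimes\CC_\chi$. Take the quotient
of the space of pairs $(\psi,\Omega)$ by $GL(2r)\times\CC^*$ with respect to the character $\det\cdot\chi$. The semistable
pairs are those with ${\rm rk}\,\psi=2r$ and $\Omega\neq0$. So the quotient $\mathcal A$ is the projectivized exterior square
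of the tautological bundle on ${\rm Gr}(2r,V)$. The diagonal torus of $GL(V)$ has isolated fixed points on
$\mathcal A$, with pairwise independent tangent weights. By (\ref{smooth}), $X$ is the zero locus of a section of
$\mathcal O(H)^{\oplus nr}$ on $\mathcal A$, and it lies in the open set $\{{\rm Pf}\,\Omega\neq0\}=U/G$.
This bundle is convex, because $\psi\Omega\psi^T$ does not vanish identically on any quasimap. So (a) applies.

A quasimap to $\mathcal A$ has two degrees, namely $d$ and the degree $k$ of the line bundle containing ${\rm Pf}\,\Omega$.
If it is generically in $U/G$, then $k\geq0$. Hence only terms with $k\geq0$ survive the restriction to $X$.
All curves in $X$ have $k=0$, so we may set the Novikov variable of $k$ to zero and remain on the cone.
For $k=0$ the form $\Omega$ is nowhere degenerate, and we are back to quasimaps into $[V\otimes\CC^{2r}/G]$.
What remains is exactly $I_X$.

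Let $\ep=0$. For $r=1$, $X$ is a complete intersection in $\PP^{n-1}\times\PP^{n-1}$, and (a) applies at once.
For $r=2$ choose a generic subspace $L'\supset L$ of codimension $2n-1$, and put $W=\varrho^{-1}(L')\subset\CC^{4n}$.
Since $o_1=2n-1$, all semistable points of $W$ still lie in $U$. They are stable and form a smooth variety of dimension $2n+1$.
The unstable locus $\varrho^{-1}(0)$ has two components, one for each family of isotropic planes in $\CC^4$, and both have
dimension $2n+1$. So $W$ is a complete intersection. At a general point of either component the differential of $\varrho$
has rank $2n-1$, and its image is transversal to the generic $L'$. Thus $W$ is generically smooth, hence reduced, and (b) applies.

The quotient $X'$ of $W$ contains $X$ as a hyperplane section. The degree $d$ term of its $I$-function is
$I_d^\circ\prod_{j=1}^d(H+j\hbar)^{2n-1}$, which is homogeneous of degree $-d$. By (b) and the string equation,
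this $I$-function equals $e^{cq/\hbar}J_{X'}(q,\hbar)$ for a constant $c$. The modification in (c) turns it into $I_X$.
By the binomial theorem, the same modification sends $e^{cq/\hbar}q^{d+H/\hbar}$ to
$$
\frac1{1-cq}\Big(\frac q{1-cq}\Big)^{d+H/\hbar}\prod_{j=1}^d(H+j\hbar).
$$
So $I_X$ differs from the series in (c) by a scalar factor and a change of variable. Both preserve the cone.
This completes the proof of the following mirror theorem.

\smallskip

{\bf Theorem 4.} In all the smooth cases (\ref{smooth}), the series (\ref{I}) satisfies
$$
I_X(q,\hbar)=\varpi_0(q)\,J_X(Q,\hbar),\qquad Q=q\,e^{\varpi_1(q)/\varpi_0(q)},
$$
and $\Phi_X$ is given by (\ref{fact}). If $X$ and $Y$ are both smooth, then for every differential operator
$\mathcal L\in\CC[q,q^{-1},\theta]$ one has the equality of rational functions
\begin{equation}\label{both}
\int_X\big(\mathcal LI_X(q,1)\big)I_X(q,-1)
=2^{(1-\ep)(4s-1)}\int_Y\big(\mathcal L\,\hat qI_Y(\hat q,1)\big)\,\hat qI_Y(\hat q,-1).
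\end{equation}

\smallskip

The last assertion is (\ref{main}) combined with (\ref{fact}), because $\theta=-\hat q\,d/d\hat q$.
The first one covers two infinite series with $r=2$, of dimensions $4s-1$. Relation (\ref{both}) applies to elliptic curves,
to the two pairs of threefolds, and to two pairs of sevenfolds with $r=s=2$. It also applies to the fivefolds
$X\subset{\rm Gr}(2,9)$ and $Y\subset\PP^8$, which form the last smooth pair of R{\o}dland's series.

Consider in more detail the case $\ep=0$, $(r,s)=(1,2)$, $n=5$. Here $X$ is the intersection of five symmetric divisors
of bidegree $(1,1)$ in $\PP^4\times\PP^4$. The series $I_X$ is the restriction to the diagonal of the standard two-variable
hypergeometric solution, and $\varpi_0=\sum_{d,k}\binom dk^5q^d$. It is annihilated by the fourth order Picard--Fuchs operator
$\mathcal D$ of \cite{BvS} and \cite[Section 2]{HT}.

Taking $\mathcal L=\theta^j\mathcal D$ in (\ref{both}) and using the Leibniz rule, we see that
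$\mathcal D\,\hat qI_Y(\hat q,1)$ is orthogonal to all derivatives of $I_Y(\hat q,-1)$.
The even cohomology of $Y$ is spanned by $1,H,H^2,H^3$ \cite{HT}, and
$\theta^jI_Y(\hat q,-1)=\hat q^{-H}(H^j+O(\hat q))$. So these derivatives form a basis for $j=0,\dots,3$, and
$\mathcal D\,\hat qI_Y(\hat q,1)=0$. This way of reading off a differential operator from correlators is used in \cite{GJN}.
Finally, $\hat qI_Y(\hat q,1)=\hat q^{1+H}(1+O(\hat q))$ with $\hat q=2^{-5}/q$. Its components are therefore
the Frobenius solutions of $\mathcal D$ at infinity, normalized as in \cite[(2-5.4)]{HT}, where the constant
$2^{-5}$ was found numerically. Together with Theorem 4 this gives our last result.

\smallskip

{\bf Theorem 5.} The $J$-function of the double quintic symmetroid $Y$ is obtained by the mirror transformation
from the Frobenius solutions of $\mathcal D$ at $q=\infty$ in the variable $\hat q=1/(32q)$.
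Thus its genus zero Gromov--Witten invariants in all degrees are those predicted by Hosono and Takagi.

\smallskip

For instance, the known Yukawa coupling of $X$ (twice that of the Reye congruence \cite{HT}) and (\ref{main}) give
\begin{gather*}
\Phi_X(\sigma^3;q)=\frac{70-40q}{(1-32q)(1+11q-q^2)},\\
\Phi_Y(\sigma^3;\hat q)=\frac{10-560\hat q}{(1-\hat q)(1-352\hat q-1024\hat q^2)} .
\end{gather*}
For $Y$, formula (\ref{I}) yields $\varpi_0=1+16\hat q+\dots$ and $\varpi_1=70\hat q+\dots$. The three-point function is then
$$
\frac{\Phi_Y(\sigma^3;\hat q)}{\varpi_0^2}\Big(\frac{d\log\hat q}{d\log Q}\Big)^3=10+550\,Q+\dots
$$

Some questions are left open. For singular $X$, Theorem 3 is a statement about the instanton sums (\ref{Phi}),
and we have not identified them with curve counts on a noncommutative resolution of $X$. The higher genus
predictions of \cite{HT} are not addressed. Since Theorem 2 allows arbitrary $d_k$, it should also apply to rank
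conditions with unequal weights, and it would be interesting to try it on further double mirror pairs,
such as the one studied in \cite{KRS}.

\begin{thebibliography}{99}

\bibitem{ARW} O. Aharony, S. S. Razamat, and B. Willett, From 3d duality to 2d duality,
{\em JHEP} {\bf 11} (2017), 090.

\bibitem{BvS} V. V. Batyrev and D. van Straten, Generalized hypergeometric functions and rational curves on
Calabi--Yau complete intersections in toric varieties, {\em Comm. Math. Phys.} {\bf 168} (1995), 493--533.

\bibitem{BZ} F. Benini and A. Zaffaroni, A topologically twisted index for three-dimensional supersymmetric
theories, {\em JHEP} {\bf 07} (2015), 127.

\bibitem{BCK} A. Bertram, I. Ciocan-Fontanine, and B. Kim, Two proofs of a conjecture of Hori and Vafa,
{\em Duke Math. J.} {\bf 126} (2005), 101--136.

\bibitem{BL} L. Borisov and A. Libgober, Stringy $E$-functions of Pfaffian--Grassmannian double mirrors,
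arXiv:1502.03702.

\bibitem{CFK} I. Ciocan-Fontanine and B. Kim, Wall-crossing in genus zero quasimap theory and mirror maps,
{\em Algebr. Geom.} {\bf 1} (2014), 400--448.

\bibitem{CCP} C. Closset, S. Cremonesi, and D. S. Park, The equivariant A-twist and gauged linear sigma models
on the two-sphere, {\em JHEP} {\bf 06} (2015), 076.

\bibitem{CMP} C. Closset, N. Mekareeya, and D. S. Park, A-twisted correlators and Hori dualities,
{\em JHEP} {\bf 08} (2017), 101.

\bibitem{Co} T. Coates, The quantum Lefschetz principle for vector bundles as a map between Givental cones,
arXiv:1405.2893.

\bibitem{CG} T. Coates and A. Givental, Quantum Riemann--Roch, Lefschetz and Serre,
{\em Ann. of Math.} {\bf 165} (2007), 15--53.

\bibitem{EHKR} R. Eager, K. Hori, J. Knapp, and M. Romo, Grade restriction rule for D-brane transport in
non-Abelian gauged linear sigma models, arXiv:2611.24250.

\bibitem{GJN} A. Gerhardus, H. Jockers, and U. Ninad, The geometry of gauged linear sigma model correlation
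functions, {\em Nucl. Phys. B} {\bf 933} (2018), 65--133.

\bibitem{Giv} A. Givental, Equivariant Gromov--Witten invariants, {\em Int. Math. Res. Notices} (1996), 613--663.

\bibitem{Hori} K. Hori, Duality in two-dimensional $(2,2)$ supersymmetric non-Abelian gauge theories,
{\em JHEP} {\bf 10} (2013), 121.

\bibitem{HTo} K. Hori and D. Tong, Aspects of non-Abelian gauge dynamics in two-dimensional
$\mathcal N=(2,2)$ theories, {\em JHEP} {\bf 05} (2007), 079.

\bibitem{HT} S. Hosono and H. Takagi, Mirror symmetry and projective geometry of Reye congruences I,
{\em J. Algebraic Geom.} {\bf 23} (2014), 279--312; arXiv:1101.2746.

\bibitem{KRS} M. Kapustka, M. Rampazzo, and P. Samal, The last Picard rank 1 double-mirror Calabi--Yau pair?,
arXiv:2609.20704.

\bibitem{Rains} E. M. Rains, Limits of elliptic hypergeometric integrals, {\em Ramanujan J.} {\bf 18} (2009), 257--306.

\bibitem{RS} J. V. Rennemo and E. Segal, Hori-mological projective duality,
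{\em Duke Math. J.} {\bf 168} (2019), 2127--2205.

\bibitem{Ro} E. A. R{\o}dland, The Pfaffian Calabi--Yau, its mirror, and their link to the Grassmannian $G(2,7)$,
{\em Compositio Math.} {\bf 122} (2000), 135--149.

\bibitem{Rui} S. N. M. Ruijsenaars, A generalized hypergeometric function satisfying four analytic difference
equations of Askey--Wilson type, {\em Comm. Math. Phys.} {\bf 206} (1999), 639--690.

\bibitem{SS1} G. A. Sarkissian and V. P. Spiridonov, The endless beta integrals, {\em SIGMA} {\bf 16} (2020), 074.

\bibitem{SS2} G. A. Sarkissian and V. P. Spiridonov, Rational hypergeometric identities, arXiv:2012.10265.

\bibitem{SS3} G. A. Sarkissian and V. P. Spiridonov, Complex and rational hypergeometric functions on root systems,
arXiv:2407.05348.

\bibitem{Tj} E. N. Tj{\o}tta, Quantum cohomology of a Pfaffian Calabi--Yau variety: verifying mirror symmetry
predictions, {\em Compositio Math.} {\bf 126} (2001), 79--89.

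\bibitem{UY} K. Ueda and Y. Yoshida, Equivariant A-twisted GLSM and Gromov--Witten invariants of CY 3-folds
in Grassmannians, {\em JHEP} {\bf 09} (2017), 128.

\bibitem{Webb} R. Webb, The abelian-nonabelian correspondence for $I$-functions, arXiv:1804.07786.

\bibitem{Zhou} Y. Zhou, Quasimap wall-crossing for GIT quotients, {\em Invent. Math.} {\bf 227} (2022), 581--660.

\end{thebibliography}

\end{document}
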